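\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amsfonts}
\usepackage{enumitem}
\usepackage[letterpaper,margin=1in]{geometry}
\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\renewcommand{\paragraph}[1]{\medskip\noindent\textbf{#1}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rmk}{Remark}

\title{Floe ORAM: Perfect Security at Overhead $O(\log^2 N)$ and Below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An oblivious RAM (ORAM) lets a client use a remote memory of $N$ words without revealing which words it uses. The strongest requirement is perfect security, under which the server's view has exactly the same distribution for every input. The best overhead known for perfect security is $O(\log^3N/\log\log N)$, whereas $O(\log^2N)$ is achievable if a small statistical error is allowed.

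This paper closes that gap. Floe ORAM is perfectly secure and has amortized overhead $O(\log^2N)$, using $O(1)$ words at the client and $O(N)$ words at the server. With $M$ words at the client, the overhead falls to $O(\log^2N/\log M+\log^{7/4}N)$, which improves on the statistical bound for any superconstant $M$. For blocks of $\Omega(\log^2N)$ bits, the overhead is $O(\log N)$, matching the lower bound of Larsen and Nielsen.

The construction adapts the idea behind Iceberg hashing: keep addresses stable by sending the few exceptions to a backyard. We show that this can be done inside secretly shuffled tables with no probability of failure.
\end{abstract}

\section{Introduction}

Encryption hides what a memory holds, but not which parts of it are used. Goldreich and Ostrovsky \cite{GO} introduced oblivious RAM to hide the latter. An ORAM replaces each \defn{access} to a memory of $N$ words with several \defn{probes} to a server, and the amortized number of probes per access is its \defn{overhead}.

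Under cryptographic assumptions the problem is settled: overhead $O(\log N)$ is achievable \cite{Opt} and necessary \cite{LN}. Without assumptions, there are two lines of work. The first allows a small statistical error. It began with Ajtai \cite{Ajtai} and reached $O(\log^2N)$ through tree-based constructions \cite{SCSL,Path,CS}. The second allows no error at all. Damg{\aa}rd, Meldgaard, and Nielsen \cite{DMN} achieved $O(\log^3N)$ in 2011, Chan, Nayak, and Shi \cite{CNS} reduced the space to linear, and Chan, Shi, Lin, and Nayak \cite{CSLN} improved the overhead to $O(\log^3N/\log\log N)$. Whether perfect security can match statistical security has remained open (see the summary of bounds in \cite{TV}).

The gap is hard to close because the statistical constructions send items to random buckets and rely on the buckets not overflowing. An overflow is correlated with what the server sees, so even a negligible chance of one destroys perfect security. We would like the following guarantees together.

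\medskip\noindent\textbf{Security:}
\begin{itemize}[noitemsep,nolistsep]
\item \textbf{No error:} the probes are independent of the accesses, and every answer is correct.
\item \textbf{No assumptions:} there is one server, and no pseudorandom function or random oracle.
\end{itemize}
\medskip\noindent\textbf{Efficiency:}
\begin{itemize}[noitemsep,nolistsep]
\item \textbf{Statistical overhead:} each access costs $O(\log^2N)$ probes, amortized.
\item \textbf{Optimal space:} the server stores $O(N)$ words and the client stores $O(1)$.
\end{itemize}

\paragraph{This paper: Floe ORAM.}
We give a construction, \defn{Floe ORAM}, with all four guarantees. Its starting point is Iceberg hashing, due to Bender, Conway, Farach-Colton, Kuszmaul, and Tagliavini \cite{Iceberg}. That table gives items stable addresses by keeping almost all of them in small front-yard bins. The rest go to a backyard, which is small enough to be handled wastefully and is never tidied up. The probabilistic analysis in \cite{Iceberg} cannot give perfect security, so we prove substitutes that hold in the worst case.

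\subsection{The guarantees of a Floe ORAM}

\paragraph{Matching and passing the statistical bound.}
With $M$ words of client memory, the overhead is
\[O\left(\frac{\log^2N}{\log M}+\log^{7/4}N\right).\]
For constant $M$ this matches the best statistical bound \cite{CS}. For $M=\log N$, which is less memory than Path ORAM \cite{Path} uses, it is $O(\log^2N/\log\log N)$. To our knowledge, no published single-server ORAM for word-size blocks achieves $o(\log^2N)$ without cryptographic assumptions or a random oracle.

\paragraph{Optimal overhead for larger blocks.}
If each address holds a block of $b$ words, then an access costs $O((b+\log N)\log N)$ word probes with a constant-size client. For $b\ge\log N$, this is $O(\log N)$ times the size of a block, which is optimal \cite{LN}.

\paragraph{Our technique for avoiding sorting: a small backyard.}
Earlier perfect constructions keep a search tree in a hierarchy of shuffled tables. Each access displaces $\log N$ pointers, each pointer passes through $\log N$ merges, and each merge sorts in order to tell parents where their children went. These are the three logarithmic factors.

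We show that a table can be merged into a larger one, with perfectly uniform results, so that almost every cell's new position follows from its old position and a tag of $O(\log\log N)$ bits. The tags can be fixed in advance, so a cell can carry one name through all of its merges. The exceptions form a backyard, and only they are sorted.

\paragraph{Our technique for short searches: an unmanaged backyard.}
The pointers displaced by an access are never put back where they came from. They stay together in a few trees owned by that access, and an index points to whole subtrees of these. As in \cite{Iceberg}, we reason with a deliberately liberal notion of exposure: a node is given up as soon as any address in its range is accessed, whether or not the node was touched. We prove that each access spoils only one pointer per level.

\begin{rmk}
Our bounds are amortized, and they count probes rather than local computation. The constants are large. We do not determine the optimal overhead for word-size blocks, where the best lower bound remains $\Omega(\log N)$.
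\end{rmk}

\subsection{Paper Outline}
\begin{itemize}[leftmargin=*,noitemsep]
\item Section~\ref{sec:place} fixes the model and proves the Placement Lemma.
\item Section~\ref{sec:shelf} uses it to give stable names to cells in shuffled tables.
\item Section~\ref{sec:search} presents a search structure that reads each cell at most once.
\item Section~\ref{sec:impl} implements that structure obliviously and proves the main theorem.
\item Section~\ref{sec:blocks} obtains optimal overhead for larger blocks.
\item Section~\ref{sec:related} discusses related work and the origins of our tools.
\end{itemize}

\section{Placement Lemma}\label{sec:place}

\paragraph{The model.}
The server stores words of $w=\Theta(\log N)$ bits. The client has $O(M)$ words, where $M\ge2$, and a source of fresh random bits. As is standard, the server sees the location and type of each probe and the boundaries between accesses, but not the contents of words. Call what it sees the \defn{trace}. An ORAM is \defn{perfectly secure} if all access sequences of the same length give the same distribution of traces.

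As in \cite{LN}, local computation is free. In particular, the client can sample exactly uniformly from any word-size range, and it knows fixed public objects such as sorting networks.

\paragraph{Parameters.}
Assume that $N$ is large. Let $L=\lceil\log_2N\rceil$ and $S=1+L/\log M$. Let $B=2^\rho$ be the smallest power of two with $B^{12}\ge L$, and let $H=13\rho$. Thus $B^{12}=\Theta(L)$ and $\rho=\Theta(\log L)$.

Let $T$ be the power of two in $(N/(2L),N/L]$. Set $T_\sigma=\min(B^\sigma,T)$, and let $\Lambda=\Theta(L/\rho)$ be the least index with $T_\Lambda=T$. Our target overhead is $O(LS+LB^9)$.

\paragraph{A toolbox.}
Each tool below acts on an array of $n=O(N)$ items of $O(1)$ words, and its trace does not depend on the items.
\begin{enumerate}[leftmargin=*]
\item \textbf{Sorting} takes $O(nS)$ probes. Indeed, for every $k\ge2$ there is a sorting network of depth $O(1+\log n/\log k)$ whose gates sort $k$ items each. This is due to Ajtai, Koml\'os, and Szemer\'edi \cite{AKS} for $k=2$ and to Chv\'atal \cite{Chv} in general.
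\item \textbf{Compaction} permutes the array so that the marked items come first. There is a deterministic algorithm that does this with $O(1)$ client words and $O(n)$ probes at fixed locations \cite[Theorem 5.1]{Opt}. It only moves items, and its moves depend only on the marks. By logging the moves, we can later \defn{undo} it at the same cost.
\item \textbf{Shuffling} applies a uniformly random permutation in $O(nS)$ expected probes. Sort by random keys from $[N^3]$, and start over if a scan finds a tie. By symmetry, the number of attempts is independent of the final permutation.
\item \textbf{Exchange} swaps the items in two disjoint marked sets of equal size, along a bijection that depends only on the sets. Compact one copy of the array for each set, swap the marked prefixes, undo both compactions, and combine the copies. This takes $O(n)$ probes.
\item \textbf{Gather and scatter} read or write $k\ge1$ secret locations in $O(n+kS)$ probes. First build the indicator vector of the locations, packed into $\lceil n/w\rceil$ words, by sorting the requests together with these words. This costs $O((n/w+k)S)=O(n+kS)$. Then compact, match the first $k$ items with the requests by sorting, restore their order, and undo the compaction.
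\end{enumerate}
For items of $f$ words, the costs of the first four tools grow by a factor of $f$. A list of secret length is padded with blanks to a public bound. We use sorts and scans to join lists and remove duplicates without further comment. A uniformly random subset of a given size can be marked in one scan, using two counters.

\paragraph{Filling a secret set of positions.}
To merge tables, we will move a small table onto a secret subset $X$ of a larger one. Perfect security requires that every $X$ be possible, including very uneven ones. The next lemma shows that, even so, almost all moves have short descriptions.

\begin{lem}[Placement Lemma]\label{lem:place}
Let $a$ and $n=O(N)$ be powers of two with $2\le a\le\min(B,n)$. There is a public function $\varphi$ such that every $X\subseteq[n]$ of size $n/a$ has a bijection $\tau_X:[n/a]\to X$ with the following properties.
\begin{enumerate}[label=(\alph*),noitemsep]
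\item Apart from at most $n/(aL)$ \defn{floaters}, every $p\in[n/a]$ has an $O(\rho)$-bit \defn{tag} with $\tau_X(p)=\varphi(p,\mathrm{tag}(p))$.
\item Given $X$ as marks, the tags and floaters can be computed with $O(n)$ probes. Items of $f$ words can be copied along $\tau_X$ or $\tau_X^{-1}$ with $O(nf)$ probes, leaving the positions outside $X$ unchanged. The trace does not depend on $X$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\varepsilon=1/(2BL)$. By \cite{AGHP}, there is a list $z_0,\dots,z_{d-1}\in\mathbb F_2^{2L}$, with $d=O((L/\varepsilon)^2)$ a power of two, on which every nontrivial character has average at most $\varepsilon$ in absolute value. This remains true after projecting onto fewer coordinates. Let $h$ be the least power of two that is at least $d/\varepsilon$. Then $\log h=O(\rho)$.

If $n\le h$, compact the array, and let $\tau_X(p)$ be the original position of the item now at $p$. That position serves as the tag.

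Otherwise, divide the array into bins of $h$ slots, indexed by $\mathbb F_2^\ell$. The first $h/a$ slots of all the bins form the \defn{front yard}, which we identify with $[n/a]$. Permute the array in four steps.
\begin{enumerate}[noitemsep]
\item Compact each bin.
\item Move the item in slot $s$ of bin $u$ to slot $s$ of bin $u+z_{s\bmod d}$.
\item Compact each bin again.
\item Exchange the marked items outside the front yard with the unmarked items inside it.
\end{enumerate}
The marked items now fill the front yard. Let $\tau_X(p)$ be the original position of the item at $p$, and call $p$ a floater if it was filled in Step 4. The floaters are our backyard. If $p$ is in bin $v$ and is not a floater, then its item started at some offset $s$ in some bin $v+z_e$, and $(e,s)$ is its tag.

To count floaters, let $c(u)$ be the initial number of marks in bin $u$, and let $\bar c(v)=\frac1d\sum_e c(v+z_e)$. The mean of $c$ is $h/a$. Passing from $c$ to $\bar c$ shrinks each nontrivial Fourier coefficient by a factor of at least $1/\varepsilon$. By Parseval's identity and Cauchy--Schwarz, the average of $|\bar c(v)-h/a|$ is therefore at most $\varepsilon h$.

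After Step 1, the marks in bin $u$ occupy a prefix, so Step 2 sends $c(u)/d\pm1$ of them along each $z_e$. Hence bin $v$ ends with $\bar c(v)\pm d$ marks. Summing over the $n/h$ bins, the number of floaters is at most
\[\frac nh(\varepsilon h+d)\le2\varepsilon n\le\frac n{aL}.\]

Each step has linear cost and can be undone. Running the steps on items that record their own moves gives the tags. Running them on the array gives $\tau_X^{-1}$. To copy along $\tau_X$, run the steps, overwrite the front yard, and undo the steps.
\end{proof}

\section{Stable Names for Shuffled Cells}\label{sec:shelf}

This section builds a hierarchy of shuffled tables, called a \defn{shelf}, in which few pointers ever need to change.

\paragraph{The structure of a shelf.}
A shelf has lengths $n_0<n_1<\dots<n_g$, which are powers of two with $n_i/n_{i-1}\le B$ and $g\le\Lambda$. An \defn{$i$-period} is an aligned run of $n_i$ accesses. Each access owns $\mu\le L$ \defn{cells}, where $\mu$ is a power of two, and $r\ge1$ of these are dummies. A cell has an $O(1)$-word payload and an identifier. Identifiers are assigned in time order.

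Table $i$ has $n_i\mu$ positions. When a $0$-period ends, its cells are shuffled into table $0$. Whenever table $i-1$ is full, its cells move to table $i$, and when table $g$ is full it is discarded. Thus, for $i\ge1$, table $i$ holds the completed $(i-1)$-periods of the current $i$-period.

Each access makes exactly $r$ \defn{reads} in each nonempty table. The caller may read each real cell at most once, after which its payload is forfeited. To make up the number, access $t$ reads, in table $i$, dummies owned by access $t-n_{i-1}$. These are in table $i$ whenever it is nonempty. No cell is read twice in the same table.

\paragraph{Planning and moving.}
When an $(i-1)$-period begins, we reserve for it a uniformly random set $X$ of $n_{i-1}\mu$ positions of table $i$, among those not yet reserved in this $i$-period. When it ends, we refresh table $i-1$ as described next, and copy it into table $i$ along $\tau_X$. A cell never changes position while its table is being read.

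\paragraph{Refreshing.}
Let $V$ be the set of positions read in the full table. Choose a uniformly random set $U$ of $|V|$ positions, and exchange $U\setminus V$ with $V\setminus U$. The cells that were read now occupy $U$. Shuffle their identifiers among $U$, by compacting, shuffling the first $|V|$ identifiers, and undoing the compaction.

\paragraph{Names.}
The \defn{itinerary} of position $p$ in table $i$ is the list of tags met by following the planned bijections from $p$ through tables $i+1,\dots,g$. A placeholder is used wherever the path meets a floater. An itinerary has $O(\Lambda\rho)=O(L)$ bits. When a period begins, we obtain the itineraries for its table by pulling those of the next table back along $\tau_X$ and prefixing the new tags. If several periods begin together, we plan the longest first.

The \defn{name} given to a cell at position $p$ of table $i$ consists of $i$, $p$, and the itinerary of $p$. It fits in $O(1)$ words. From the name, the client computes the cell's position in a later table by applying the functions $\varphi$, without any probes.

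A cell is \defn{renamed} when it enters table $0$. It is also renamed on entering table $i$ if it lay in $U\cup V$ during the preceding refresh or was a floater in the move. Every other cell follows its itinerary, so a cell's latest name always gives its position. After each move, we extract the renamed cells by compaction and report them to the caller. We also scatter their names into a \defn{directory} indexed by identifier.

\begin{lem}\label{lem:shelfcost}
Amortized over an epoch of $n_g$ accesses, a shelf uses $O(\mu S+grS+gB\mu)$ expected probes per access and reports a padded list of $O(\mu+gr)$ names per access. It occupies $O(n_g\mu)$ words.
\end{lem}
\begin{proof}
Table $0$ costs $O(\mu S)$ probes and $\mu$ names per access. Consider a move into table $i$. We have $|U|=|V|\le rn_{i-1}$, and there are at most $n_{i-1}\mu/L\le n_{i-1}$ floaters. So $O(rn_{i-1})$ cells are renamed. The part of the directory concerned is a public stretch of $n_{i-1}\mu$ identifiers. Planning, refreshing, moving, and renaming therefore cost $O(n_i\mu+rn_{i-1}S)$, once every $n_{i-1}$ accesses. The table sizes form a geometric series.
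\end{proof}

\begin{lem}\label{lem:shelfsec}
Fix the identifiers read by each access. For each $i\ge1$ and each $i$-period, the positions read in table $i$ form a uniformly random sequence of distinct positions. These sequences are mutually independent.
\end{lem}
\begin{proof}
For a period $J$, let $\pi_J$ be the bijection from its cells to positions in its table, and let $\pi'_J$ be the bijection after the refresh. Let $V_J$ be the sequence of positions read in that table during $J$. Let $O_J$ consist of $V_J$ and the corresponding sequences for all shorter periods inside $J$. We show by induction that $O_J$ has the claimed distribution, and that $\pi'_J$ is uniform and independent of $O_J$. Both are determined by random choices belonging to $J$ and the periods inside it. For $0$-periods, the claim holds because of the shuffle.

Let $J_1,\dots,J_a$ be the periods of the next smaller length in $J$. Their reserved sets $X_1,\dots,X_a$ form a uniformly random ordered partition into equal parts. On the cells of $J_c$ we have $\pi_J=\tau_{X_c}\circ\pi'_{J_c}$. Given the partition and all the $O_{J_c}$, these restrictions are independent uniform bijections onto the sets $X_c$. Hence $\pi_J$ is uniform and independent of the $O_{J_c}$. Since $V_J$ is the image under $\pi_J$ of a fixed sequence of distinct identifiers, $O_J$ has the claimed distribution.

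Now condition on $O_J$. The unread cells are uniformly arranged outside $V_J$. The exchange depends only on $U$ and $V_J$, so given $U$, it leaves them uniformly arranged outside $U$. The read cells are uniformly arranged inside $U$, and $U$ is uniform. Thus $\pi'_J$ is uniform, whatever the value of $O_J$.
\end{proof}

\section{A Read-Once Search Structure}\label{sec:search}

We now describe the logical structure of a Floe ORAM. Everything in this section is a deterministic function of the access sequence. Section~\ref{sec:impl} explains how to carry it out obliviously.

\paragraph{Levels.}
Time is divided into \defn{epochs} of $T$ accesses. Within an epoch, access $t$ is to address $x_t$. A \defn{$\sigma$-window} is an aligned run of $T_\sigma$ accesses. There are levels $0,\dots,\Lambda$, and level $\sigma<\Lambda$ holds the accesses in the completed $\sigma$-windows of the current $(\sigma+1)$-window.

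We group the levels into \defn{strips} of $B^4$ consecutive levels, and the strips into \defn{bands} of $B^8$ levels. There are $O(B^8/\rho)$ strips and $O(B^4/\rho)$ bands.

\paragraph{Entries and nodes.}
An \defn{entry} is an interval of addresses together with a pointer or, if the interval is a single address, possibly a value. A \defn{node} is a list of at most three entries with consecutive intervals. Its interval is their union, and any entry pointing to it carries that interval.

Each node is stored in three cells, called its \defn{main}, \defn{left}, and \defn{right} copies. A pointer identifies all three.

\paragraph{The index.}
Each level has an \defn{index}, which is a forest with $H$ layers of nodes. The entries in its lowest layer are its \defn{bottom entries}, and they partition $[N]$. The entries pointing to its top layer are its \defn{root entries}. To \defn{group} a list of entries is to cut it into nodes of two or three entries, or into one node if it has only one entry. An index is built by grouping $H$ times.

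At the start of an epoch, the bottom entries of level $\Lambda$ are the $N$ values. A level $\sigma<\Lambda$ is \defn{reset} by building its index on the root entries of level $\sigma+1$. At other times, its bottom entries may also point to nodes of the trees described below, at level $\sigma$. We will see that level $0$ has a single root entry.

\paragraph{The walk.}
Access $t$ starts at this root entry and repeatedly follows the entry containing $x_t$, reading main copies, until it finds a value. It \defn{collects} all the other entries that it sees. Their intervals partition $[N]\setminus\{x_t\}$.

Suppose that the walk reads nodes $u_1,\dots,u_k$ in some strip. The entries collected from them to the left of $x_t$, if any, are consecutive. We regard them as the entries of a virtual node, the left \defn{trail} of $t$ in this strip. A trail takes no space. A pointer to it consists of $x_t$, the side, and a pointer to $u_1$. A later walk that follows this pointer \defn{replays} the trail: it reads the left copies of $u_1,\dots,u_k$, steering by $x_t$, and so recovers the entries. It then follows one of them and collects the others as usual. Right trails are symmetric.

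\paragraph{The backyard.}
Access $t$ stores what it collected in binary trees, whose leaves are nodes with one entry each, in address order.
\begin{itemize}[leftmargin=*,noitemsep]
\item For each band, a \defn{left tree} and a \defn{right tree} hold the entries collected on each side of $x_t$ from nodes (not trails) in that band.
\item One \defn{far tree} holds the pointers to the trails of $t$, the entries that $t$ collected from trails it replayed, and the value of $x_t$ after the access.
\end{itemize}
When $t$ is at level $\sigma$, its far tree and its two trees for the band of $\sigma$ are at level $\sigma$. Their entries are never rearranged.

We will show that a walk reads at most $2H$ nodes per level and replays at most one trail per band. So we can give each possible leaf a fixed slot in a complete binary tree, ignoring subtrees that are entirely blank. A left or right tree has $O(\rho B^8)$ slots. The far tree has two slots per strip and $O(\rho B^4)$ per band, for a total of $O(B^8)$. Every tree has at most $H$ nodes on a root-to-leaf path.

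A pointer to a tree node, once it is copied out of its tree or created for the index, refers to the tree's current level. It \defn{lapses} when the tree leaves that level. A pointer to an index node lapses when its level is reset. A pointer to a trail lapses when a pointer to one of $u_1,\dots,u_k$ would.

\paragraph{Maintenance.}
After access $t$, let $\sigma$ be largest with $T_\sigma\mid t$. If $\sigma=\Lambda$, a new epoch begins, and we build level $\Lambda$ and reset all the others. Otherwise, the last $T_\sigma$ accesses enter level $\sigma$, we \defn{update} its index as described below, and we reset levels $\sigma-1,\dots,0$ in that order.

\paragraph{Exposure and soundness.}
The trees and trails of an access are born when that access ends, and an index node is born when it is created. A node or trail is \defn{exposed} once an address in its interval is accessed after its birth.

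A value entry is \defn{sound} if it holds the current value. A pointer entry is sound if it has not lapsed, its target is unexposed, and all entries of its target are sound. If the target is a leaf at level $\sigma$, we also require the \defn{leaf rule}: its entry is a value, a pointer to a node at a level above $\sigma$, or a pointer to a trail in a later band. An access can destroy the soundness only of entries that contain its address.

Fix $\sigma<\Lambda$. Call \defn{deep} the tree nodes at level $\sigma$, all nodes at higher levels, and the trails in bands after that of $\sigma$. Everything else is \defn{shallow}. Along sound entries, deep targets lead only to deep targets and values. Moreover, no pointer to a deep target lapses before the current $(\sigma+1)$-window ends.

The \defn{$\sigma$-entries} of access $t$ are the following entries of its trees:
\begin{itemize}[leftmargin=*,noitemsep]
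\item those collected from deep trails, or from deep nodes in the band of $\sigma$;
\item the pointers to its own trails in later bands; and
\item the value of $x_t$.
\end{itemize}
They partition an interval $E_t$. This is the interval of the first deep target on the walk, or $\{x_t\}$ if there is none.

\paragraph{Each access spoils one entry.}
Fix a $\sigma$-window. Let $P$ start as the list of bottom entries of level $\sigma$. After each access $t$ in the window, remove the member of $P$ containing $x_t$ and insert the $\sigma$-entries of $t$.

\begin{lem}[Exposure Lemma]\label{lem:expose}
Suppose that the root entries of level $\sigma$ are sound when the window begins, and that the walks in the window follow only sound entries. Then the member removed by access $t$ has interval $E_t$. Throughout the window, $P$ is a partition of $[N]$ into sound entries.
\end{lem}
\begin{proof}
We use induction on $t$. Let $e$ be the last entry that the walk follows out of a shallow node or trail. Then $e$ has interval $E_t$, and it is a value or points to a deep target. We first show that $e$ is a copy of a past or present member of $P$.

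The only shallow nodes, other than leaves, that can contain such an entry are the lowest index nodes of level $\sigma$. That index does not change during the window, so its bottom entries are the initial members of $P$. Two cases remain.
\begin{itemize}[leftmargin=*]
\item \emph{The entry $e$ lies in a shallow trail.} By the leaf rule, the trail was reached from a level below $\sigma$. Those levels hold only accesses from this window. So the trail's owner collected $e$ during this window, from a node in the band of $\sigma$ or an earlier band.
\item \emph{The entry $e$ lies in a leaf at a level below $\sigma$.} The leaf's owner is again in this window. If $e$ is the owner's value, points to one of its trails, or was collected from a deep trail, then $e$ is a $\sigma$-entry of the owner. If $e$ was collected from a shallow trail, the previous case applies to the owner's walk. Otherwise the leaf is in a left or right tree, and $e$ was collected from a node in the band of $\sigma$ or an earlier band.
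\end{itemize}
It therefore suffices to consider an entry collected during this window from such a node $u$. If $u$ is deep, then it is in the band of $\sigma$, and $e$ is a $\sigma$-entry. If $u$ is shallow, then it is not a leaf, since nothing is collected from a leaf. So $u$ is a lowest index node of level $\sigma$, and $e$ is an initial member.

Suppose that $e$ is a pointer. Had it been removed from $P$, an address in its interval would have been accessed after its target was born. This contradicts soundness, so $e$ is still a member. If $e$ is a value, then $\{x_t\}$ was once the interval of a member. It still is, because $P$ is only ever refined. In both cases, the member removed has interval $E_t$.

The other members do not contain $x_t$, so they stay sound. The entries collected by $t$ were sound and do not contain $x_t$. Its trails are newly born and consist of such entries, and its value is current. So the new members are sound as well. Finally, all members are values or point to deep targets, so none lapses during the window.
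\end{proof}

\paragraph{Updating the index.}
Suppose that the $\sigma$-window has ended and the $(\sigma+1)$-window has not. Let $K=T_\sigma$. We turn the new members of the final list $P$ into new bottom entries, as follows.

Members collected from tree nodes at level $\sigma$ become bottom entries themselves. There are at most $HK$ of these.

Every other $\sigma$-entry obeys the leaf rule for level $\sigma$. In each of the $3K$ trees entering the level, these entries occupy one range of slots. By Lemma~\ref{lem:expose}, at most $K$ of them were removed from $P$, which leaves at most $4K$ ranges. Cover each range by at most $2H$ complete subtrees, and make the pointers to those subtrees bottom entries. The subtrees are unexposed because their leaves are still in $P$.

This gives at most $9HK$ new bottom entries, which refine the old ones that contain an accessed address. We now work up through the layers of the index. In each exposed node, we replace the entries containing an accessed address with the new entries that refine them. We then group the resulting list into new nodes, whose pointers are the new entries for the next layer.

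\begin{lem}\label{lem:logic}
At the start of every $\sigma$-window, level $\sigma$ has at most $T_\sigma$ root entries, and they are sound. Every walk returns the current value. At each level it reads at most $H$ index nodes followed by at most $H$ nodes of one tree, and it replays at most one trail per band. No copy of a node is read twice.
\end{lem}
\begin{proof}
We use induction on time. A newly built level $\Lambda$ is sound, and so is a level reset on sound root entries. After an update, the bottom entries are sound by Lemma~\ref{lem:expose} and the construction above. Every index node is either new or was not exposed, so the root entries are sound.

Grouping never shortens a list, and it creates a node with one entry only when the whole layer has one entry. So each layer has a single node, or at most half as many nodes as entries. Level $\Lambda$ has $N\le2^HT$ bottom entries. Level $\sigma<\Lambda$ starts with at most $T_{\sigma+1}$ and gains at most $9HT_{\sigma+1}$ before its next reset. Since $(1+9H)B\le2^H$, the bound on root entries follows.

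Every access starts a $0$-window, so its walk follows only sound entries. The leaf rule then gives the bounds per level and per band.

A walk reads a main copy only if the node is unexposed, and doing so exposes it. A left copy is read only when replaying the left trail of the unique access that read the main copy. That trail is exposed by its first replay. The same holds on the right.
\end{proof}

\section{Making the Structure Oblivious}\label{sec:impl}

We now lay the structure out on the server and account for its cost. All costs per access are amortized and in expectation.

\paragraph{Storing the trees.}
The far trees live in one shelf, with $n_i=T_i$ and $\mu=O(B^8)$. The left and right trees of a band with first level $s$ live in a shelf with $n_i=T_{s+i}$ and $\mu=O(\rho B^8)$. That shelf has one readable table for each level of the band below $\Lambda$. In both cases $r=2H$, and blank nodes occupy cells like any others. We also keep plain copies of all trees in a \defn{log}, in time order, with each entry labeled by where it was collected.

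Summed over all the shelves, $\sum\mu=O(B^{12})=O(L)$ and $\sum gr=O(\Lambda H)=O(L)$. Also $\sum gB\mu=O(\Lambda\rho B^9)=O(LB^9)$. By Lemma~\ref{lem:shelfcost}, the shelves cost $O(LS+LB^9)$ probes and rename $O(L)$ cells per access.

An inner tree node points to its children by name. A pointer outside its tree holds the level and the resolved positions, which remain correct until it lapses. So the only pointers affected by a renaming are in the three copies of the parent.

After access $t$, with $\sigma$ largest such that $T_\sigma\mid t$, every renamed cell that was not discarded is at level $\sigma$. We gather the names of the parents from the directory, and scatter the children's new names into them. For $k$ renamed cells, this \defn{repair} costs $O(T_{\sigma+1}\rho B^8+kS)$. Over all levels, it costs $O(LB^9+LS)$ per access.

\paragraph{Storing the indexes.}
Each time level $\sigma<\Lambda$ is reset, we create a table of $O(\rho T_{\sigma+1})$ positions and a shuffled list of those positions. Level $\Lambda$ gets a table of $O(N)$ positions in each epoch. Positions are handed out in the order of the list, in padded batches of public size. They go to the copies of new nodes, and to $2H$ dummies for each access. No position is handed out twice.

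The initial layers have geometrically decreasing size bounds. They are built by scans and written with one scatter. A reset therefore costs $O(\rho T_{\sigma+1}S)$, which over all levels is $O(LS)$ per access.

At the end of an epoch, we merge the logged values into a plain array of all $N$ values by sorting, and rebuild level $\Lambda$. This costs $O(NS)$ per epoch, which is $O(LS)$ per access.

\paragraph{Performing a walk.}
We visit the strips in order and make two passes over each. The first replays a trail if the current entry points to one in this strip, and the second advances the walk. At each level, a pass makes $H$ reads in the index table, followed by $H$ reads in each of the level's two shelf tables if they are nonempty. A read is real if the pointer being followed leads into that table, and otherwise it goes to a dummy. The next dummy's position is fetched in either case. By Lemma~\ref{lem:logic}, this schedule suffices.

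Collected entries are written to fixed slots, with blanks for dummy reads. After each first pass, we scan its slots to find the entry containing $x_t$ and conditionally copy the others into the far tree. The walk and the construction of the logged trees take $O(L)$ probes.

\paragraph{Performing an update.}
Let $K=T_\sigma$. We first find the $\sigma$-entries that were removed from $P$. By Lemma~\ref{lem:expose}, any two intervals $E_t$ in the window are disjoint or have the later one inside the earlier one. Access $t'$ removes an entry of $t$ exactly when $E_t$ is the parent of $E_{t'}$ in this nesting, where equal intervals are nested in time order.

To find the parents, sort the endpoints as parentheses and compute the depths with a scan. Then join each interval with the last interval of the preceding depth that opens before it. Next, for all $t'$ at once, search for $x_{t'}$ in the three logged trees of its parent, using $H$ rounds of gathers. Mark the leaves found with a scatter.

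A bottom-up scan of each logged tree now identifies the new bottom entries, and the directories supply the positions of the covering subtrees. One compaction extracts these at most $9HK$ entries. So far the cost is $O(HKS+HK\rho B^8)$.

The exposed index nodes are those containing one of the $K$ addresses. We find them by joining the addresses with the root entries and descending with $H$ gathers. Each layer has at most $K$ of them. We then regroup each layer with sorts and scans, and scatter the new nodes into the table. If $q_j$ bounds the number of new entries at layer $j$, we may take
\[q_0=9HK,\qquad q_{j+1}=K+\lceil(q_j+3K)/2\rceil.\]
Thus $\sum_jq_j=O(HK)$, which also justifies the size of the index table. Regrouping costs $O(HKS+H\rho BK)$, including the replacement of the exposed root entries.

Dividing by $K$ and summing over the $\Lambda$ levels, updates cost $O(LS+L\rho B^8)=O(LS+LB^9)$ per access.

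\paragraph{Putting the pieces together.}
We can now state the main theorem.

\begin{thm}\label{thm:main}
For every $M\ge2$, Floe ORAM simulates a memory of $N$ words with the following guarantees.
\begin{itemize}
\item \textbf{Perfect Security.} All access sequences of the same length give the same distribution of traces.
\item \textbf{Perfect Correctness.} Every access returns the current value.
\item \textbf{Time Efficiency.} Initialization and $q$ accesses make an expected number of probes that is
\[O\left(N\log N+q\left(\frac{\log^2N}{\log M}+\log^{7/4}N\right)\right).\]
\item \textbf{Space Efficiency.} The server stores $O(N)$ words and the client stores $O(M)$.
\end{itemize}
\end{thm}
\begin{proof}
Correctness follows from Lemma~\ref{lem:logic}. The costs above total $O(T(LS+LB^9))$ per epoch, and $B^9=O(L^{3/4})$. One epoch costs $O(N\log N)$, which covers initialization and an unfinished epoch. The log and the shelves occupy $O(TL)=O(N)$ words, as do the indexes and the scratch space. Only sorting uses more than $O(1)$ client words.

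For security, fix an access sequence and extend it to a whole number of epochs. The trace consists of probes at fixed locations, repeated shuffle attempts, and reads. The numbers of attempts are independent of the accesses and of all the permutations produced. The schedule of reads is fixed, so it remains to consider their positions.

The access sequence alone determines which identifiers are read in each shelf. It also determines which items of each index's shuffled list are read. By Lemma~\ref{lem:logic}, no real cell is read twice. Hence the reads in each index table form a uniformly random sequence of distinct positions. By Lemma~\ref{lem:shelfsec}, so do the reads in each shelf table during each period. All these sequences are independent, and their joint distribution does not involve the access sequence.
\end{proof}

\begin{cor}
There are perfectly secure ORAMs with linear space and overhead $O(\log^2N)$ for $M=O(1)$, overhead $O(\log^2N/\log\log N)$ for $M=\log N$, and overhead $O(\log^{7/4}N)$ for $M=2^{\log^{1/4}N}$.
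\end{cor}

\begin{rmk}
For $M=O(1)$, the probe bound can be made to hold with probability one. To shuffle, recursively shuffle the two halves, and interleave them by undoing the compaction of a uniformly random subset. This takes $O(n\log n)$ probes at fixed locations (compare \cite{Opt,CSLN}).
\end{rmk}

\section{Optimal Overhead for Larger Blocks}\label{sec:blocks}

Suppose now that each address holds a block of $b$ words. We keep the search structure, but each value becomes the location of a block.

\paragraph{Recently accessed blocks.}
Add a \defn{data shelf} with $n_j=2^j$ for $0\le j\le\log T$, and with $\mu=2$ and $r=1$. The real cell of access $t$ holds the block at $x_t$ after the access. This shelf has more than $\Lambda$ tables, so we omit itineraries and rename every cell at every move. Lemma~\ref{lem:shelfsec} is unaffected. Above table $0$, payloads are moved only by exchanges and by Lemma~\ref{lem:place}, and are never sorted. The data shelf therefore costs $O(L(b+S))$ per access.

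The value entry in the far tree of $t$ holds the name of this cell. That entry sits in a leaf, so it is never collected, and the leaf is the only node that needs repair.

Suppose that $2^j<T$ is the largest power of two dividing $t$. The cells renamed after access $t$ belong to the last $2^j$ accesses. These are all at the level $\sigma$ with $T_\sigma\le2^j<T_{\sigma+1}$. The repair thus costs $O(T_{\sigma+1}B^8+2^jS)=O(2^j(B^9+S))$. Summed over $j$, this is $O(LB^9+LS)$ per access.

\paragraph{The remaining blocks.}
At the start of an epoch, all $N$ blocks and $T$ dummies are in a \defn{top table}, in uniformly random order. The bottom entries of level $\Lambda$ hold the positions of the blocks. After its walk, an access makes one read in the top table and one in each nonempty data table. One of these reads fetches its block, and the others go to dummies. Only the next access to an address follows a given value entry, so no cell is read twice.

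At the end of the epoch, compact the $T$ cells read in the top table. They include the old block of every address accessed in the epoch. Overwrite each with its latest version by joining with a log of the blocks, and undo the compaction. Then refresh the table as in Section~\ref{sec:shelf}, shuffling the payloads along with the identifiers. As in Lemma~\ref{lem:shelfsec}, the new order is uniform and independent of all earlier reads. Finally, sort the identifiers to obtain the new positions. The total cost is $O(Nb+TbL+NS)$, which is $O(bL+LS)$ per access.

Combining this with Theorem~\ref{thm:main} gives the following.

\begin{thm}\label{thm:blocks}
For every $b\ge1$ and $M\ge2$, there is a perfectly secure and perfectly correct ORAM for $N$ blocks of $b$ words, with $O(Nb)$ words at the server and $O(M)$ at the client. After an initial cost of $O(Nb\log N)$, its expected amortized number of word probes per access is
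\[O\left(b\log N+\frac{\log^2N}{\log M}+\log^{7/4}N\right).\]
\end{thm}

Larsen and Nielsen \cite{LN} prove that an online ORAM for $N$ blocks of $D$ bits, with $m$ bits of client memory, transfers $\Omega(D\log(ND/m))$ bits per access, amortized and in expectation. This holds even for computational security.

\begin{cor}
For $\log N\le b\le\sqrt N$ and $O(1)$ words of client memory, the optimal bandwidth overhead of perfectly secure ORAM is $\Theta(\log N)$.
\end{cor}

\section{Other Related Work on Oblivious RAM}\label{sec:related}

The closest earlier constructions are those of \cite{DMN,CNS,CSLN}. From them we take the framework of shuffled tables whose cells are read once, with parents recording the positions of their children. The hierarchy of tables goes back to \cite{GO}. Reusing the hidden order of unread cells in a merge is due to PanORAMa \cite{Pan} and OptORAMa \cite{Opt}, and it was used for perfect security in \cite{CSLN}.

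Other work on perfect security considers different models or objectives. Raskin and Simkin \cite{RS} bound the worst-case cost of each access, with polynomial overhead. Thie{\ss}en and Vahrenhold \cite{TV} achieve $O(\log N)$ when the addresses are known in advance. Chan et al.~\cite{CKNPS} achieve $O(\log^2N)$ with three non-colluding servers.

The small backyard, stable addresses, and the idea of a liberal exposure rule come from Iceberg hashing \cite{Iceberg}. Our itineraries have the same purpose as its waterfall addressing, which is to locate an item cheaply as a table grows. Describing a position by a few bits relative to known information is the idea of tiny pointers \cite{Tiny}. Balancing marked items along an expander is familiar from Pippenger's superconcentrators \cite{Pip}, and our refresh is a partial Fisher--Yates shuffle. The index uses path copying \cite{DSST}, and it links levels by fractional cascading \cite{CG} as in the lookahead arrays of \cite{COLA}.

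It remains open whether the bound of Theorem~\ref{thm:main} can be achieved for every individual access, and whether $o(\log^2N)$ is possible with a constant-size client, even with statistical security.

\end{document}
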